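\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Definition}[Theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\sT}{\mathsf{T}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Var}{\mathrm{Var}}
\newcommand{\Err}{\mathrm{Err}}
\newcommand{\eps}{\varepsilon}
\newcommand{\eop}{\hfill$\Box$\medskip}

\begin{document}

\begin{center}
{\Large\bf Mass generation and large charge fluctuations.\\[1mm]
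Proof of the Jancovici--Lebowitz--Manificat law at high temperature, and of its electrostatic part at all temperatures}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{quote}\footnotesize
Let $D_R$ be the net charge in a ball of radius $R$ for the one-component plasma in dimension $d\ge2$. Jancovici, Lebowitz and Manificat predicted in 1993 that $|D_R|$ exceeds $R^\alpha$ with probability $\exp(-R^{\varphi(\alpha)+o(1)})$, where $\varphi$ has three affine branches: a Gaussian one for $\alpha<d-1$, and two electrostatic ones.

We prove this law on the torus, uniformly in the volume and with exact constants. The two electrostatic branches, including the hole probability, are obtained at every temperature. The Gaussian branch is obtained at high temperature. For the latter we follow the scheme of Magnen and Unterberger: an intermediate field with imaginary coupling receives a mass from its two-point insertions, and the rest of the interaction is controlled by a forest expansion.
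\end{quote}

\tableofcontents

\section{Introduction}

Let $d\ge2$, let $\T=(\R/L\Z)^d$ be a torus whose volume $N=L^d$ is an integer, and let $g$ be its Green function: $-\Delta g=\delta-L^{-d}$, $\int g=0$. The {\em one-component plasma} at inverse temperature $\beta$ is the law $\P$ of $N$ points of $\T$ with density proportional to
\[
\exp\Big(-\beta\sum_{i<j}g(x_i-x_j)\Big).
\]
Write $\cN=\sum_i\delta_{x_i}$. The {\em charge} of the ball $B_R$ is $D_R=\cN(B_R)-|B_R|$. For independent points it would fluctuate like $R^{d/2}$, but Coulomb forces push the fluctuations to the boundary of the ball. Jancovici, Lebowitz and Manificat \cite{JLM} predicted, for $d=2,3$, how rare large charges are. In general dimension their law (the {\em JLM law}) reads
\begin{equation}\label{eq:JLM}
\P(|D_R|\ge R^\alpha)=e^{-R^{\varphi(\alpha)+o(1)}},\qquad
\varphi(\alpha)=\begin{cases}2\alpha-(d-1),&\frac{d-1}2<\alpha\le d-1,\\ 3\alpha-2(d-1),&d-1\le\alpha\le d,\\ 2\alpha-(d-2),&\alpha\ge d.\end{cases}
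\end{equation}

The first branch comes from Gaussian fluctuations with a variance of surface order. The other two come from electrostatics. Given $Q\ge-|B_R|$, define $R'$ by $|B_{R'}|=|B_R|+Q$, and let $S$ be the shell between the radii $R$ and $R'$. The cheapest way to create the charge $Q$ should be to empty $S$ and to pile up its particles along $\partial B_R$. With $\omega_d=|\partial B_1|$, the energy of this condenser is
\begin{equation}\label{eq:energy}
\cE(R,Q)=\frac12\int_S\Big(\frac{|B_{R'}|-|B_{|x|}|}{\omega_d|x|^{d-1}}\Big)^2dx .
\end{equation}
Direct integration gives $\cE\sim|Q|^3/(6\omega_d^2R^{2d-2})$ when $|Q|\ll R^d$. When $Q\gg R^d$ it gives $\cE\sim\frac{Q^2}{8\pi}\log\frac Q{R^2}$ for $d=2$, and $\cE\sim Q^2/(2(d-2)\omega_dR^{d-2})$ for $d\ge3$.

The prediction has been checked for the Ginibre ensemble \cite{Shi,FL}, which is the determinantal case $d=2$, $\beta=4\pi$ in our units. Its analogue is known for the zeros of the Gaussian entire function \cite{NSV} and for the hierarchical plasma \cite{NY}. For the true plasma at general temperature, Thoma \cite{Tho} obtained the predicted overcrowding bound for the highest values of $\alpha$. The local laws of Armstrong and Serfaty \cite{AS} give tail bounds which are weaker than (\ref{eq:JLM}) on the middle branch. Lebl\'e \cite{Leb} proved a tail bound just below $\alpha=1$ in the plane, and lists the JLM law as an open problem. For the variance alone see also \cite{LR}.

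Our starting point is a mechanism which Magnen and Unterberger \cite{MU} used for another purpose, namely to make the L\'evy area of a very rough Gaussian path converge. They weight the path by a positive-definite quadratic form in the area, and linearize the weight by an {\em intermediate field} $\sigma$ with imaginary coupling. The chain of two-point insertions on a $\sigma$-line is a divergent geometric series. They put its sum into the covariance of $\sigma$ as a {\em mass counterterm}, and control the remainder by a cluster expansion. In the plasma the density plays the part of the area, and the series is
\[
\frac1{|k|^2}-\frac{\beta}{|k|^4}+\frac{\beta^2}{|k|^6}-\c\cdots=\frac1{|k|^2+\beta}.
\]
It diverges exactly at the long wavelengths which govern $D_R$. Once the mass is in the covariance, a source coupled to $D_R$ becomes a shift of $\sigma$ which is felt only near $\partial B_R$. This is what makes the whole generating function of $D_R$ of surface order.

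The precise statements are the following. The event $\{D_R/Q\ge1\}$ covers both signs of $Q$.

\begin{Theorem}[electrostatic regime, every temperature]\label{th:1}
Fix $d\ge2$ and $\beta>0$. Let $L,R,Q$ vary in such a way that
\[
R\to\infty,\qquad |Q|/R^{d-1}\to\infty,\qquad Q\ge-|B_R|,\qquad L\ge10\max(R,R').
\]
Then
\[
\log\P(D_R/Q\ge1)=-(1+o(1))\,\beta\,\cE(R,Q).
\]
In particular, $\log\P(\cN(B_R)=0)\sim-\beta\omega_dR^{d+2}/(2d^2(d+2))$.
\end{Theorem}

\begin{Theorem}[Gaussian regime, high temperature]\label{th:2}
For every $d\ge2$ there are $\beta_0,c,C>0$ such that, if $\beta\le\beta_0$ and $\beta^{-1/2}\le R\le L/10$,
\[
c\,\beta^{-1/2}R^{d-1}\le\Var(D_R)\le C\beta^{-1/2}R^{d-1}.
\]
Fix $\beta\le\beta_0$, and let $R\to\infty$ with $L\ge10R$ and $R^{(d-1)/2}\ll|Q|\ll R^{d-1}$. Then
\[
\log\P(D_R/Q\ge1)=-(1+o(1))\,\frac{Q^2}{2\Var(D_R)} .
\]
\end{Theorem}

\begin{Corollary}[JLM law]\label{cor:JLM}
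Let $d\ge2$ and $L\ge CR^{\max(1,\alpha/d)}$, with $C=C(d)$ large. Then (\ref{eq:JLM}) holds for all $\alpha>(d-1)/2$ if $\beta\le\beta_0$, and for all $\alpha>d-1$ at every $\beta>0$.
\end{Corollary}

The corollary follows from the two theorems; for $\alpha=d-1$ use monotonicity in $\alpha$ and the continuity of $\varphi$. Since $L$ may be arbitrarily large, the results also hold for every infinite-volume limit of $\P$. We do {\em not} prove the Gaussian branch for $\beta>\beta_0$, we do not compute the constant at the crossover $|Q|\asymp R^{d-1}$, and we treat periodic boundary conditions only.

Expansions for Coulomb systems have a long history. Brydges and Federbush \cite{BF} proved Debye screening by combining the sine-Gordon transformation, a Mayer series for the short-range forces and a Peierls expansion. Imbrie \cite{Imb} treated three-dimensional jellium, and Yang \cite{Yan} the planar two-component gas. We use these three ingredients, in a shorter arrangement suggested by \cite{MU}. Boursier and Lebl\'e \cite{BL} have recently proved that the planar one-component plasma has a fluid phase. So screening at high temperature is not our claim, and we have not determined whether the planar case of Theorem \ref{th:2} could also be extracted from \cite{BL}. Our proof does not use these results.

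Theorem \ref{th:1} needs no expansion. It rests on a weak substitute for the mass, valid at every temperature: the mean potential is almost constant for any background which is bounded above and below. Turning a source into a change of background is a standard device \cite{LS,BBNY}. The one-particle moves that we use are instances of Thoma's isotropic averaging \cite{Tho}, and our use of the maximum principle is in the spirit of the ground state arguments of \cite{LRY}.

The article is organized as follows. Section 2 proves the estimate on the mean potential. Section 3 recalls three classical facts on cluster expansions. Section 4 introduces the intermediate field and its mass, and Section 5 defines the polymer model. Section 6 contains the domination bounds, the Gaussian bounds and the proofs of the two theorems. The proof of Theorem \ref{th:1}, in \S\ref{sec:final1}, uses Section 2 only. Section 7 lists the notations.

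\section{Backgrounds and mean potential}\label{sec:mean}

In this section $\beta$ is arbitrary and $L\ge10$. The constants $c,C$ depend only on $d$, $\beta$ and the number $\kappa$ of Definition \ref{def:tilt}. Functions and configurations on $\T$ are identified with periodic ones on $\R^d$.

Fix a smooth radial probability density $\chi$, positive in the open unit ball and zero outside. Put $\chi_r=r^{-d}\chi(\cdot/r)$ and $u^*=\chi*u$. Let $g_\chi$ be the compactly supported solution of $-\Delta g_\chi=\delta-\chi$. By Newton's theorem $g_\chi\ge0$, and $g_\chi\ge c$ on $B_{1/2}$. Moreover $u-u^*=g_\chi*(-\Delta u)$.

\subsection{Tilted measures}

\begin{Definition}[tilt, background, potential]\label{def:tilt}
For $f\in C^\infty(\T)$, let $\P_f$ be the probability measure proportional to $e^{\beta\int f\,d\cN}\,\P$. Its {\em background} is $\rho_f=1-\Delta f$. We call $f$ {\em $(\kappa,M)$-admissible} if $0<\kappa\le\rho_f\le M$. The {\em potential} is $V=g*\cN-f$, and $V_j=V-g(\cdot-x_j)$.
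\end{Definition}

Note that $\kappa\le1\le M$ and $-\Delta V=\cN-\rho_f$. Since $-\Delta V_j\ge\sum_{i\ne j}\delta_{x_i}-M$,
\begin{equation}\label{eq:super}
V_j-V_j^*\ge\sum_{i\ne j}g_\chi(\cdot-x_i)-CM .
\end{equation}
Given the other points, $x_j$ has a density proportional to $e^{-\beta V_j}$. Exchanging the names of $x_j$ and $y$ therefore gives, for every $\Psi\ge0$,
\begin{equation}\label{eq:swap}
\E_f\sum_j\int\Psi(x_j,y)\,e^{\beta(V_j(x_j)-V_j(y))}\,dy=\E_f\sum_j\int\Psi(y,x_j)\,dy .
\end{equation}

\begin{Lemma}[local particle number]\label{lem:number}
If $f$ is $(\kappa,M)$-admissible, then for every $a$,
\[
\E_f\,\cN(B(a,1))\le CM,\qquad \E_f\,e^{c\,\cN(B(a,1))}\le e^{CM}.
\]
\end{Lemma}

{\bf Proof.} Let $n_a=\cN(B(a,\frac14))$ and $\bar n=\sup_a\E_fn_a\in(0,N]$. Take $\Psi(x,y)=\one_{B(a,1/4)}(x)\chi(y-x)$ in (\ref{eq:swap}). By Jensen's inequality in $y$ and (\ref{eq:super}),
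\[
\E_f[n_ae^{cn_a}]\le e^{CM}\,\E_f\,\cN(B(a,\tfrac54))\le Ce^{CM}\bar n .
\]
The function $ne^{cn}$ is convex, so $\bar ne^{c\bar n}\le Ce^{CM}\bar n$. Hence $\bar n\le CM$, and then $\E_fe^{cn_a}\le e^{CM}$. Cover the unit ball by balls of radius $\frac14$ and use H\"older's inequality. \eop

\subsection{The mean potential is almost constant}

\begin{Proposition}[screening at every temperature]\label{prop:screen}
If $f$ is $(\kappa,M)$-admissible, then for all $x,y\in\R^d$,
\[
|\E_fV^*(x)-\E_fV^*(y)|\le C\big(M+\log(2+|x-y|)\big).
\]
\end{Proposition}

{\bf Proof.} The idea is that a high potential at $x$ forces some particle near $x$ to sit at a high potential, and this particle would rather jump to $y$.

{\em First step (finding the particle).} Fix the configuration. The function
\[
\Phi(x')=V^*(x')-\frac{\kappa}{4d}|x'-x|^2
\]
attains its maximum on $\R^d$ at some point $x_0$. We have $\Delta\Phi=\rho_f^*-\cN^*-\kappa/2$ and $\Delta\Phi(x_0)\le0$. So $\cN^*(x_0)>0$, and there is a particle $x_j$ with $|x_j-x_0|<1$.

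On $B(x_0,3)$ the function $\Phi(x_0)-\Phi$ is nonnegative and vanishes at the centre. Its Laplacian is bounded there by $C(M+\cN(B(x_j,5)))$. By Harnack's inequality with bounded right-hand side, its value at $x_j$ obeys a bound of the same form. Since $\Phi(x)\le\Phi(x_0)$,
\[
V^*(x)\le V^*(x_j)-\frac\kappa{4d}|x_j-x|^2+C\big(M+\cN(B(x_j,5))\big).
\]

{\em Second step (removing its own field).} Put $Z_j=V_j(x_j)-V_j^*(y)$. By (\ref{eq:super}),
\[
V^*(x_j)-V^*(y)\le Z_j+CM+g^*(0)-g^*(y-x_j).
\]
The standard bound $|\nabla g(v)|\le C|v|^{1-d}$ on the torus gives $g^*(0)-g^*(v)\le C\log(2+|v|)$. For $a\in\Z^d$ let
\[
Y_a=C\,\cN(B(a,5+\sqrt d))+\max\{(Z_j)_+:\ x_j\in a+[0,1)^d\},
\]
where an empty maximum is $0$. The two steps yield
\begin{equation}\label{eq:pathwise}
V^*(x)-V^*(y)\le C\big(M+\log(2+|x-y|)\big)+\sup_{a\in\Z^d}\big(Y_a-c|a-x|^2\big).
\end{equation}

{\em Third step (the jump).} Take $\Psi(x',y')=\one_{a+[0,1)^d}(x')\chi(y'-y)$ in (\ref{eq:swap}). Jensen's inequality and Lemma \ref{lem:number} give
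\[
\E_f\sum_j\one_{a+[0,1)^d}(x_j)\,e^{\beta Z_j}\le\E_f\,\cN^*(y)\le CM .
\]
With Lemma \ref{lem:number} and H\"older's inequality we get $\E_fe^{c'Y_a}\le e^{CM}$ for some $c'>0$. The mean of the supremum in (\ref{eq:pathwise}) is therefore at most
\[
\frac1{c'}\log\sum_a e^{CM-c'c|a-x|^2}\le CM .
\]
Finally exchange $x$ and $y$. \eop

\begin{Definition}[shell function]
A {\em shell function of width $w$} is a function $G=\chi*G_0$, where $G_0$ is smooth, radial, supported in $B_{L/3}$, and $\Delta G_0$ is supported in a spherical shell of width $w$ (the inner radius may be $0$). We set
\[
\Err(G)=\|\Delta G_0\|_1\big(M+\log(2+w)\big).
\]
\end{Definition}

\begin{Corollary}[Laplace transforms]\label{cor:laplace}
Let $G$ be a shell function and $t\in\R$. If $f$ and $f+tG$ are $(\kappa,M)$-admissible, then
\begin{align}
\Big|\E_f\int G\,(d\cN-\rho_f\,dx)\Big|&\le C\,\Err(G),\label{eq:mean}\\
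\Big|\log\E_f\,e^{\beta t\int G(d\cN-\rho_fdx)}-\frac{\beta t^2}2\int|\nabla G|^2\Big|&\le C|t|\,\Err(G).\label{eq:laplace}
\end{align}
\end{Corollary}

{\bf Proof.} The mean in (\ref{eq:mean}) equals $-\int\Delta G_0\;\E_fV^*$. The radial function $\Delta G_0$ has integral zero on each ray, for the measure $r^{d-1}dr$. Apply Proposition \ref{prop:screen} on each ray.

The derivative in $t$ of the logarithm in (\ref{eq:laplace}) is $\beta\,\E_{f+tG}\int G(d\cN-\rho_fdx)$. Since $\rho_{f+tG}-\rho_f=-t\Delta G$, it equals $\beta t\int|\nabla G|^2+O(\Err(G))$ by (\ref{eq:mean}). Admissibility is a convex condition, so we may integrate from $0$ to $t$. \eop

\section{Cluster expansions: the tools}

We use three classical results.

\begin{Proposition}[Mayer series \cite{Pen,Rue}]\label{prop:Mayer}
Let $v\ge0$ be a pair potential on $\T$, and $\zeta$ a complex function with $e\|\zeta\|_\infty\int v<1$. Then
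\[
\Xi(\zeta):=\sum_{n\ge0}\frac1{n!}\int e^{-\sum_{i<j}v(x_i-x_j)}\prod_i\zeta(x_i)dx_i
=\exp\sum_{n\ge1}\frac1{n!}\int\phi_n\prod_i\zeta(x_i)dx_i .
\]
The Ursell functions $\phi_n$ are real, symmetric and translation invariant, $\phi_1=1$, and $|\phi_n|\le\sum_{\mathcal T}\prod_{\{i,j\}\in\mathcal T}v(x_i-x_j)$. The sum runs over the $n^{n-2}$ trees on $\{1,\dots,n\}$.
\end{Proposition}

Let $\cA$ be a finite set. To a partition of $\cA$ associate the matrix with $s_{ab}=1$ if $a,b$ are in the same class and $s_{ab}=0$ otherwise. Let $\cS$ be the convex hull of these {\em partition matrices}. Its elements are positive semi-definite.

\begin{Proposition}[forest formula \cite{BK,AR}]\label{prop:forest}
Let $I$ be a smooth function on $\cS$ of the off-diagonal entries. Then
\[
I(s\equiv1)=\sum_{\mathcal F}\int_{[0,1]^{\mathcal F}}d\mathbf w\,\Big(\prod_{l\in\mathcal F}\frac{\partial}{\partial s_l}\Big)I\big(s^{\mathcal F}(\mathbf w)\big).
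\]
The sum runs over the forests on $\cA$. The entry $s^{\mathcal F}_{ab}(\mathbf w)$ is the minimum of $w_l$ along the path from $a$ to $b$, and is $0$ if there is no such path.
\end{Proposition}

The matrix $s^{\mathcal F}(\mathbf w)$ does lie in $\cS$: it is the average over $t\in[0,1]$ of the partition into components of the graph $\{l:w_l>t\}$.

\begin{Proposition}[Koteck\'y--Preiss criterion \cite{KP}]\label{prop:KP}
Consider a countable set of polymers $Y$ with sizes $|Y|>0$, and a symmetric reflexive relation $\nsim$ of incompatibility. Let $\hat W\ge0$ be summable, with
\[
\sum_{Y'\nsim Y}\hat W(Y')e^{|Y'|}\le|Y|\qquad\text{for all }Y.
\]
For complex weights $|W|\le\hat W$, let $\cP=\sum\prod W(Y)$, the sum running over finite sets of mutually compatible polymers. Then $\cP\ne0$, $\log\cP$ is analytic in the weights, and $|\partial\log\cP/\partial W(Y)|\le e^{|Y|}$.
\end{Proposition}

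\section{Intermediate field and mass renormalization}\label{sec:mass}

From here to \S\ref{sec:final2}, lengths are measured in units of the Debye length $\beta^{-1/2}$, and we keep the letters $L,R$. The density is then $z=\beta^{-d/2}$, so that $N=zL^d$. The pair potential, including the factor $\beta$, is $g/z$, and $D_R=\cN(B_R)-z|B_R|$. We assume $1\le R\le L/10$ and write $\one_B$ for the indicator of $B_R$.

We tile $\T$ by cubes $\Delta$ of equal side, with $L'=\lfloor L\rfloor$ cubes in each direction. The side lies in $[1,2]$. An {\em edge} $e$ is a pair of cubes with a common face; we locate it at one of the two. If $u$ is constant on each cube, $du(e)$ is its jump across $e$. The pairing $(u,u')=\int uu'$ is bilinear.

There is one auxiliary parameter $\eta\le\frac14$. It is chosen small depending on $d$, and then $z$ is taken large. Constants $c,C$ depend on $d$ only. Constants $K$ may also depend on $\eta$, but never on $z,L,R$.

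\subsection{The mass counterterm}

Split $g=g_s+g_l+\mathrm{const}$, where $g_l=g*\chi_\eta*\chi_\eta$ and $g_s$ is the compactly supported solution of $-\Delta g_s=\delta-\chi_\eta*\chi_\eta$. Then $g_s\ge0$ has range $2\eta$, and $b:=\int g_s=C\eta^2$.

Apply Proposition \ref{prop:Mayer} to $v=g_s/z$. For $\lambda\in[\frac12,2]$ define a signed measure on {\em clusters} $\mathbf x=(x_1,\dots,x_n)$ by
\[
\nu=\sum_{n\ge1}\nu_n,\qquad d\nu_n=\frac{\lambda^nz^{n-1}}{n!}\,\phi_n(\mathbf x)\,d\mathbf x .
\]
Thus $d\nu_1=\lambda\,dx$. For $n\ge2$ the tree bound shows that
\begin{equation}\label{eq:marginal}
\text{each one-point marginal of $|\nu_n|$ has density at most $(Cb)^{n-1}$.}
\end{equation}
It also shows that the points of a cluster are connected by steps of length at most $\frac12$.

Write $\psi[\mathbf x]=\sum_i\psi(x_i)$. By translation invariance and (\ref{eq:marginal}), $\int\psi[\mathbf x]\,d\nu=(\lambda+O(b))\int\psi$. By the intermediate value theorem we can fix $\lambda=1+O(b)$ so that
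\begin{equation}\label{eq:linear}
\int\psi[\mathbf x]\,d\nu=\int\psi\qquad\text{for all }\psi .
\end{equation}

\begin{Definition}[interaction and mass counterterm]
The {\em interaction} $U$ and the symmetric {\em mass operator} $\cB$ are defined by
\[
U(\psi)=z\int\Big(e^{i\psi[\mathbf x]/\sqrt z}-1-\frac{i\psi[\mathbf x]}{\sqrt z}\Big)d\nu,\qquad
(\psi,\cB\psi)=\int\psi[\mathbf x]^2\,d\nu .
\]
\end{Definition}

As in \cite{MU}, the counterterm is chosen to cancel the two-point part exactly:
\begin{equation}\label{eq:remainder}
U(\psi)+\tfrac12(\psi,\cB\psi)=\int r(\psi[\mathbf x])\,d\nu,\qquad
r(y)=z\Big(e^{iy/\sqrt z}-1-\frac{iy}{\sqrt z}\Big)+\frac{y^2}2 ,
\end{equation}
and $r$ vanishes to third order at $0$.

By (\ref{eq:marginal}) and (\ref{eq:linear}), $\cB$ is the identity plus the convolution with an even function $\mathsf b$ such that $\int e^{|x|}|\mathsf b|\le Cb$. Regard $\mathsf b$ as a function on $[-L/2,L/2]^d$. The symbol $\hat\cB=1+\hat{\mathsf b}$ is then defined on all of $\R^d$. It is real, $|\hat\cB-1|\le Cb\le\frac12$, and each of its derivatives is bounded uniformly in $z$ and $L$.

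\begin{Lemma}[intermediate field]\label{lem:SG}
Let $\sigma=\sigma_0+\sigma'$, where $\sigma_0$ is a constant and $\sigma'$ is the centred Gaussian field with covariance $g_l$. For real $\tau$ put
\[
Z(\tau)=\int_0^{2\pi\sqrt z}d\sigma_0\;\E\,e^{U(\sigma-\tau\one_B)} .
\]
Then $\E\,e^{-i\tau D_R/\sqrt z}=Z(\tau)/Z(0)$.
\end{Lemma}

{\bf Proof.} By Proposition \ref{prop:Mayer} and (\ref{eq:linear}), for real $\psi$,
\begin{equation}\label{eq:expU}
e^{U(\psi)}=\frac{\Xi(\lambda ze^{i\psi/\sqrt z})}{\Xi(\lambda z)}\,e^{-i\sqrt z\int\psi}.
\end{equation}
Take $\psi=\sigma-\tau\one_B$ and expand $\Xi$ in the number of particles. Since $\int\sigma'=0$, the integral over $\sigma_0$ keeps only the term with $N$ particles. The expectation over $\sigma'$ produces $\exp(-z^{-1}\sum_{i<j}g_l(x_i-x_j))$ times a constant. The terms containing $\tau$ combine into $e^{-i\tau D_R/\sqrt z}$. \eop

\subsection{The screened covariance}

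\begin{Definition}[screened covariance]
Let $\mathcal D(k)=|k|^2+\hat\cB(k)\hat\chi(\eta k)^2$. Define convolution operators on $\T$ by their symbols:
\[
\hat{\mathsf c}=\frac{\hat\chi(\eta k)}{\sqrt{\mathcal D}},\qquad
\hat\Gamma=\hat{\mathsf c}^{\,2},\qquad
\hat\sT=\hat\Gamma\hat\cB-1=-\frac{|k|^2}{\mathcal D},\qquad
\hat A=\frac{\hat\cB|k|^2}{\mathcal D}.
\]
We denote by $\xi$ the centred Gaussian field with covariance $\Gamma$, and by $\|\cdot\|_\Gamma$ its Cameron--Martin norm.
\end{Definition}

Complete the square in each Fourier mode, including $k=0$. For bounded real $u$ and any integrable functional $G$ this gives
\begin{equation}\label{eq:square}
\int_\R d\sigma_0\;\E\Big[e^{-\frac12(\sigma-u,\cB(\sigma-u))}G(\sigma-u)\Big]=Z_0\,e^{-\frac12(u,Au)}\,\E\,G(\xi+\sT u),
\end{equation}
where $Z_0>0$ does not depend on $u$. The same computation, together with $|\hat\chi|\le1$, shows that for any $\xi_0$ in the Cameron--Martin space and $\sigma=\xi_0+\Gamma\cB u$,
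\begin{equation}\label{eq:variational}
\|\xi_0\|_\Gamma^2+(u,Au)\ge\|\nabla\sigma\|_2^2+(\sigma-u,\cB(\sigma-u)).
\end{equation}
Here $\sigma-u=\xi_0+\sT u$.

Let $j(t)=(1+t)^{-d-1}$. For two cubes or edges, $j(\cdot,\cdot)$ is $j$ evaluated at their distance.

\begin{Lemma}[kernel estimates]\label{lem:kernel}
Let $u,u'$ be real and constant on each cube.
\begin{itemize}
\item[(i)] $\int dy\,\sup_\Delta|\mathsf c(\cdot-y)|\,\sup_{\Delta'}|\mathsf c(\cdot-y)|\le Kj(\Delta,\Delta')$, and $\E\|\xi\|^2_{H^1(\Delta)}\le K$.
\item[(ii)] $\sup_\Delta|\sT u|\le K\sum_e|du(e)|\,j(\Delta,e)$, and
\[
|(u,Au')|\le K\sum_{e,e'}|du(e)|\,|du'(e')|\,j(e,e').
\]
\item[(iii)] There is a function $p$ of the cubes, with $0<p\le K$ and $\sum_\Delta p(\Delta)\le KR^{d-1}$, such that
\[
\sup_\Delta|\sT\one_B|\le p(\Delta),\qquad|(u,A\one_B)|\le\sum_e|du(e)|\,p(e).
\]
\item[(iv)] $(u,Au)\ge c\sum_e|du(e)|^2$, and $cR^{d-1}\le(\one_B,A\one_B)\le KR^{d-1}$.
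\end{itemize}
\end{Lemma}

{\bf Proof.} We have $\mathcal D\ge c(1+|k|^2)$. Hence $\hat{\mathsf c}$, $\hat\Gamma\hat\cB$ and $\hat{\mathsf k}:=\hat\cB\hat\chi(\eta k)/\mathcal D$ are Schwartz functions, with seminorms bounded uniformly in $z$ and $L$. Their periodized kernels, and the derivatives of these, decay faster than any power. This gives (i).

The kernel of $\Gamma\cB$ has integral one, so
\[
\sT u(x)=\int(\Gamma\cB)(x-y)\,(u(y)-u(x))\,dy .
\]
The same formula holds for $\nabla\mathsf k*u$, with the kernel $\nabla\mathsf k$. Now $|u(y)-u(x)|$ is at most the sum of $|du(e)|$ over the edges within distance $C(1+|x-y|)$ of $x$. Also $\one_B(y)=\one_B(x)$ if $|x-y|<\mathrm{dist}(x,\partial B_R)$. Therefore
\begin{align*}
|\sT u(x)|+|\nabla\mathsf k*u(x)|&\le K\sum_e|du(e)|\,j(\mathrm{dist}(x,e)),\\
|\sT\one_B(x)|+|\nabla\mathsf k*\one_B(x)|&\le K\,j(\mathrm{dist}(x,\partial B_R)).
\end{align*}
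The last function has integral at most $KR^{d-1}$. Comparing symbols, one checks that for all $f,f'\in L^2$,
\[
(f,Af')=(\sT f,\cB\sT f')+(\nabla\mathsf k*f,\nabla\mathsf k*f').
\]
Since $j*j\le Cj$, this gives (ii). It also gives (iii), with $p=K\,j*j(\mathrm{dist}(\cdot,\partial B_R))$, and the upper bound in (iv).

By (\ref{eq:variational}) with $\xi_0=0$, $(f,Af)\ge\inf_\sigma(\|\nabla\sigma\|_2^2+\frac12\|\sigma-f\|_2^2)$. For $f=u$, apply the Poincar\'e inequality on each pair of neighbouring cubes. For $f=\one_B$, apply it on $cR^{d-1}$ disjoint unit balls centred on $\partial B_R$. This gives the two lower bounds. \eop

\section{Definition of the polymer model}\label{sec:model}

\subsection{Heights}

Because the charge is quantized, $|e^U|$ has a maximum at every multiple of $2\pi\sqrt z$. We record which of these wells the field occupies in each cube. Let
\[
\Theta(y)=\frac1{\sqrt{2\pi}}\int_{-\pi\sqrt z}^{\pi\sqrt z}e^{-(y-t)^2/2}\,dt .
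\]
This is an entire function, and $\sum_{h\in\Z}\Theta(y-2\pi\sqrt z\,h)=1$. Let $\bar\psi_\Delta$ be the average of $\psi$ on $\Delta$.

A {\em block} is a non-empty set $X$ of cubes whose union is connected (cubes are closed here). The cubes met by a cluster form a block, its {\em support}. Let $\cR_X(\psi)$ be the part of the integral (\ref{eq:remainder}) coming from the clusters with support $X$. Put
\[
F_{\{\Delta\}}(\psi)=\Theta(\bar\psi_\Delta)\,e^{\cR_{\{\Delta\}}(\psi)}-1,\qquad
F_X(\psi)=e^{\cR_X(\psi)}-1\quad(|X|\ge2).
\]

A {\em height function} $h$ is an integer-valued function which is constant on each cube. We write $u=2\pi\sqrt z\,h$. Insert into $Z(\tau)$ the identity
\[
1=\sum_h\prod_\Delta\Theta(\bar\psi_\Delta),\qquad\psi=\sigma-\tau\one_B-u .
\]
By (\ref{eq:expU}), $e^{U(\psi+u)}=e^{U(\psi)}e^{-2\pi iz\int h}$, and $e^U$ is bounded on real fields. Since $zL^d$ is an integer, the integrand is invariant under $(\sigma_0,h)\mapsto(\sigma_0+2\pi\sqrt z,h+1)$. So we may integrate $\sigma_0$ over $\R$ and sum over $h$ modulo constants. Using (\ref{eq:remainder}) and (\ref{eq:square}) we obtain
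\begin{equation}\label{eq:ZP}
Z(\tau)=Z_0\,e^{-\frac12\tau^2(\one_B,A\one_B)}\,\cP(\tau),
\end{equation}
where
\begin{equation}\label{eq:P}
\cP(\tau)=\sum_{h}e^{-2\pi iz\int h-\tau(u,A\one_B)-\frac12(u,Au)}\;\E\prod_X\big(1+F_X(\xi+\sT u+\tau\sT\one_B)\big).
\end{equation}
The source now enters only through $\sT\one_B$ and $A\one_B$, which are concentrated near $\partial B_R$.

\subsection{Atoms}

Call two edges {\em adjacent} if they belong to a common plaquette of the lattice of cubes. Split the support of $dh$ into connected components. The {\em size} of a component is the sum of $|dh(e)|$ over its edges.

The restriction of $dh$ to a component is a closed form. If the size is less than $L'/4$, the component lies in a box of side less than $L'/2$. Since $d\ge2$, there is a straight loop avoiding this box in each coordinate direction. So the form has no periods, and it is the gradient of a height function. The remaining components, taken together, also form a gradient.

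\begin{Definition}[contours, atoms, slots]
\begin{itemize}
\item[(i)] A {\em contour} $\gamma$ is a non-constant height function $h_\gamma$, modulo constants, of one of two types. Either $dh_\gamma$ has a single component, of size less than $L'/4$. Or all its components have size at least $L'/4$, and then $\gamma$ is called {\em large}. We write $u_\gamma=2\pi\sqrt z\,h_\gamma$.
\item[(ii)] An {\em atom} is a block or a contour. Two atoms are {\em incompatible} if they are equal, if they are contours with overlapping or adjacent supports, or if they are both large contours.
\item[(iii)] A block has one {\em slot} at each of its cubes. A contour has $|dh_\gamma(e)|$ slots at each edge $e$. The number of slots of an atom $a$ is denoted by $|a|$.
\end{itemize}
\end{Definition}

Height functions modulo constants correspond bijectively to families of compatible contours, through $h=\sum h_\gamma$.

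There are at most $C^n$ atoms with $n$ slots and with a slot at a given cube. There are also at most $C^n$ large contours with $n$ slots in total. Indeed, a large contour has at most $4n/L'$ components, and the choice of their positions costs at most $(dL'^d)^{4n/L'}\le C^n$.

\subsection{Polymers}

Let $\cA$ be a finite family of compatible atoms, and let $s\in\cS$. Give each block $X\in\cA$ its own Gaussian field $\xi_X$, with $\E\,\xi_X(x)\xi_{X'}(y)=s_{XX'}\Gamma(x-y)$. Give each atom its own source parameter $\tau_a$. Set $\psi_X=\xi_X+\sum_{\gamma\in\cA}s_{X\gamma}\sT u_\gamma$ and
\begin{multline*}
I_\cA(s)=\prod_{\gamma\in\cA}e^{-2\pi iz\int h_\gamma-\tau_\gamma(u_\gamma,A\one_B)}\\
\times\exp\Big(-\frac12\sum_{\gamma,\gamma'\in\cA}s_{\gamma\gamma'}(u_\gamma,Au_{\gamma'})\Big)\;\E\prod_{X\in\cA}F_X(\psi_X+\tau_X\sT\one_B).
\end{multline*}
Expanding the product in (\ref{eq:P}) gives $\cP(\tau)=\sum_\cA I_\cA(s\equiv1)$, with all $\tau_a=\tau$.

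\begin{Definition}[polymers]
A {\em polymer} $Y$ is a non-empty finite family of compatible atoms. Its size is $|Y|=\sum_{a\in Y}|a|$. Two polymers are incompatible if they contain incompatible atoms. The weight of $Y$ is
\[
W(Y)=\sum_{\mathcal T\text{ tree on }Y}\int_{[0,1]^{\mathcal T}}d\mathbf w\,\Big(\prod_{l\in\mathcal T}\frac\partial{\partial s_l}\Big)I_Y\big(s^{\mathcal T}(\mathbf w)\big).
\]
\end{Definition}

The function $I_\cA$ factorizes when $s$ is block diagonal. By Proposition \ref{prop:forest}, $\cP(\tau)$ is therefore the partition function of the polymer gas with weights $W$. The bounds below justify the differentiations and show that all the sums converge absolutely.

\section{Bounds}

\subsection{Domination bounds}

The functions $F_X$ are small for small fields. For large fields they grow like the exponential of a quadratic form. The point is that this form is strictly smaller than the massive Gaussian action. Put $n_X(\psi)=\sum_{\Delta\in X}\|\psi\|^2_{H^1(\Delta)}$.

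\begin{Lemma}[domination]\label{lem:dom}
There is $c_2=c_2(d)>0$ such that the following holds for $\eta$ small and $z$ large, with $\delta=Cb$. There are quadratic forms $0\le q_X\le4\delta^{(|X|-1)/4}n_X$ such that
\begin{align}
|F_X(\psi+\psi')|&\le Cz^{-1/(2d)}\,\delta^{(|X|-1)/4}\,e^{q_X(\psi)/2},\label{eq:dom1}\\
\sum_Xq_X(\psi)&\le(1-c_2)\Big[(\psi,\cB\psi)+\sum_\Delta\|\nabla\psi\|^2_{L^2(\Delta)}\Big].\label{eq:dom2}
\end{align}
Here $\psi$ is any real function which is smooth on each cube, and $\psi'$ is any complex function with $\|\psi'\|_\infty\le2$.
\end{Lemma}

{\bf Proof.} {\em First step (clusters with at least two points).} For complex $y$,
\begin{equation}\label{eq:r}
|r(y)|\le Ce^{|\mathrm{Im}\,y|}\min\big(|y|^2,\,z^{-1/d}|y|^{2+2/d}\big).
\end{equation}
Let $\cR'_X$ be the contribution to $\cR_X$ of the clusters with $n\ge2$ points. Such a cluster also has $n\ge|X|$ points, and $|\mathrm{Im}\,\psi'[\mathbf x]|\le2n$. Use (\ref{eq:marginal}), (\ref{eq:r}) and the Sobolev embedding $H^1(\Delta)\subset L^{2+2/d}(\Delta)$. With $\delta_X=\delta^{\max(1,|X|-1)}$, this gives
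\begin{equation}\label{eq:Rprime}
|\cR'_X(\psi+\psi')|\le\delta_X\min\Big(|X|+\|\psi\|^2_{L^2(X)},\ z^{-1/d}\big(|X|+n_X(\psi)^2\big)\Big).
\end{equation}
If $|X|\ge2$, then $\cR_X=\cR'_X$ and $|F_X|\le|\cR_X|e^{|\cR_X|}$. Since $n_X^2\le C\delta_X^{-1/2}\exp(\delta_X^{1/4}n_X)$, we get (\ref{eq:dom1}) with $q_X=4\delta_X^{1/4}n_X$.

{\em Second step (one cube, large fields).} Let $X=\{\Delta\}$, so that $\cR_X=\lambda\int_\Delta r(\psi)+\cR'_X$. For real $\theta$ one has
\[
|\theta|\le\mathrm{dist}(\theta,2\pi\Z)+2(|\theta|-\pi)_+,\qquad\text{hence}\qquad
\theta^2\le\pi^2(1-\cos\theta)+8(|\theta|-\pi)_+^2 .
\]
Take $c_1=2^{-d-7}$. For real $y$ it follows that
\[
\mathrm{Re}\,r(y)\le(\tfrac12-c_1)y^2+8c_1(|y|-\pi\sqrt z)_+^2 .
\]
Adding to $y$ a complex number of modulus at most $2$ changes $r$ by at most $C(1+|y|)$. Next,
\[
(|\psi|-\pi\sqrt z)^2_+\le2(|\bar\psi_\Delta|-\pi\sqrt z)_+^2+2|\psi-\bar\psi_\Delta|^2,
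\]
and $\|\psi-\bar\psi_\Delta\|_{L^2(\Delta)}\le\|\nabla\psi\|_{L^2(\Delta)}$. We also have $|\Delta|\le2^d$ and $\lambda=1+O(b)\le2$. With the first bound in (\ref{eq:Rprime}) we find, for $\eta$ small,
\[
\mathrm{Re}\,\cR_X(\psi+\psi')\le C+\frac{1-c_1}2\|\psi\|^2_{L^2(\Delta)}+\frac1{16}\|\nabla\psi\|^2_{L^2(\Delta)}+\frac14(|\bar\psi_\Delta|-\pi\sqrt z)_+^2 .
\]
The last term is cancelled by the factor $\Theta$, because
\[
|\Theta(y+y')|\le Ce^{-(|y|-\pi\sqrt z)_+^2/4}\qquad(y\in\R,\ |y'|\le2).
\]
Define $q_X=(1-\frac{c_1}2)\|\psi\|^2_{L^2(\Delta)}+\frac12\|\nabla\psi\|^2_{L^2(\Delta)}$. We have shown that
\[
|F_X(\psi+\psi')|\,e^{-q_X(\psi)/2}\le Ce^{-c_1n_X(\psi)/4}.
\]
This implies (\ref{eq:dom1}) when $n_X(\psi)\ge z^{1/(4d)}$.

{\em Third step (one cube, small fields).} If $n_X(\psi)\le z^{1/(4d)}$, then $|\cR_X|\le Cz^{-1/(2d)}$ by (\ref{eq:r}) and (\ref{eq:Rprime}). Moreover $|\bar\psi_\Delta|\le z^{1/(8d)}$, so $\Theta$ differs from $1$ by at most $Ce^{-z}$. This gives (\ref{eq:dom1}) again.

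Finally, at most $C^n$ blocks of size $n$ contain a given cube. So the blocks with $|X|\ge2$ contribute at most $C\delta^{1/4}\sum_\Delta\|\psi\|_{H^1(\Delta)}^2$ to $\sum_X q_X$. Since $\cB\ge1-Cb$, (\ref{eq:dom2}) holds with $c_2=c_1/4$ for $\eta$ small. \eop

\subsection{Gaussian bounds}

\begin{Lemma}[stability under interpolation]\label{lem:gauss}
Let $\cA$ be a compatible family containing $n$ blocks, and let $s\in\cS$. Then
\[
J(s):=\exp\Big(-\frac12\sum_{\gamma,\gamma'}s_{\gamma\gamma'}(u_\gamma,Au_{\gamma'})\Big)\,\E\exp\Big(\frac12\sum_{X\in\cA}q_X(\psi_X)\Big)\le\exp\Big(Kn-cz\sum_{\gamma\in\cA}|\gamma|\Big).
\]
\end{Lemma}

{\bf Proof.} {\em Reduction to partitions.} Suppose first that the $q_X$ have finite rank. Write $e^{q_X(\psi)/2}=\E\,e^{\pi_X(\psi)}$, where the $\pi_X$ are independent Gaussian linear functionals. For fixed $(\pi_X)$, integration over the $\xi_X$ gives the exponential of an affine function of $s$. So $J$ is a convex function on $\cS$. By monotone convergence this remains true without the rank assumption. It is therefore enough to treat partition matrices.

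For such a matrix, $J$ factorizes over the classes. Each factor has the form
\[
e^{-\frac12(u,Au)}\,\E\,e^{\frac12q(\xi+\sT u)},
\]
where $q$ is a sum of distinct forms $q_X$, and $u$ is a sum of $u_\gamma$ over compatible contours.

{\em One class.} Combining (\ref{eq:dom2}) with (\ref{eq:variational}) gives, for every $\xi_0$ in the Cameron--Martin space,
\[
q(\xi_0+\sT u)\le(1-c_2)\big(\|\xi_0\|_\Gamma^2+(u,Au)\big).
\]
The same inequality holds with $u=0$. So the eigenvalues $\mu_i$ of $q$ relative to $\|\cdot\|_\Gamma^2$ are at most $1-c_2$. Their sum is $\E\,q(\xi)$. The Gaussian integral equals
\[
\prod_i(1-\mu_i)^{-1/2}\,\exp\Big(\frac12\sup_{\xi_0}\big[q(\xi_0+\sT u)-\|\xi_0\|_\Gamma^2\big]\Big),
\]
which is at most
\[
\exp\Big(\frac{\E\,q(\xi)}{2c_2}+\frac{1-c_2}2(u,Au)\Big).
\]
By Lemma \ref{lem:kernel}(i), $\E\,q_X(\xi)\le K$ for each block. By Lemma \ref{lem:kernel}(iv), $(u,Au)\ge cz\sum|\gamma|$, because the jumps of $h$ are integers and compatible contours have disjoint supports. \eop

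The same proof works if every $q_X$ is multiplied by $1+c_2/2$. Together with the Cauchy estimates below, this gives uniform integrability of all derivatives. Hence $I_\cA$ is smooth on $\cS$.

\subsection{Bounds for polymers}

For an atom $a$, let $p_a$ be the maximum of $p$ over its slots. Define
\[
\eps_X=Kz^{-1/(2d)}\delta^{(|X|-1)/4},\qquad\eps_\gamma=e^{-cz|\gamma|},
\]
with suitable $K$ and $c$. A {\em slotted tree} on $Y$ is a tree in which each end of each line is assigned to a slot of the corresponding atom. For a slot $o$, let $k_o$ be the number of ends assigned to it.

\begin{Lemma}[one polymer]\label{lem:one}
For $z$ large, if $|\tau_a|\,p_a\le1$ for all $a\in Y$, then
\[
|W(Y)|\le\hat W(Y):=\prod_{a\in Y}\eps_a\sum_{\text{slotted trees}}\ \prod_{\text{lines }\{o,o'\}}Kj(o,o')\ \prod_ok_o!\ .
\]
\end{Lemma}

{\bf Proof.} Write $D_X[f]$ for the derivative of $F_X$ in the direction $f$. The derivatives in $s$ act on $I_Y$ as follows:
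\[
\frac\partial{\partial s_{XX'}}=\int dy\,D_X[\mathsf c(\cdot-y)]\,D_{X'}[\mathsf c(\cdot-y)],\qquad
\frac\partial{\partial s_{X\gamma}}=D_X[\sT u_\gamma],\qquad
\frac\partial{\partial s_{\gamma\gamma'}}=-(u_\gamma,Au_{\gamma'}).
\]
The first formula is Gaussian integration by parts. Split each direction into its restrictions to the cubes of $X$, and normalize these in $L^\infty$. By Lemma \ref{lem:kernel}(i) and (ii), each line is bounded by a sum over pairs of slots. A pair $\{o,o'\}$ has weight $Kj(o,o')$, times $\sqrt z$ for each end at a contour.

Consider a block with $k_o$ normalized derivatives at each slot $o$. Apply Cauchy's formula with radius $1/k_o$ in each direction at $o$. The field is shifted by at most $1$ in $L^\infty$, and the source shifts it by at most $1$ more. So (\ref{eq:dom1}) applies, at the price of a factor $\prod_ok_o^{k_o}\le\prod_oe^{k_o}k_o!$.

At a slot of a contour use $z^{k_o/2}\le k_o!\,e^{\sqrt z}$. By Lemma \ref{lem:kernel}(iii), the source factor of a contour is at most $e^{2\pi\sqrt z|\gamma|}$.

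What remains is $J(s)$, which is bounded by Lemma \ref{lem:gauss}. For $z$ large, the factor $e^{-cz|\gamma|}$ in that bound absorbs $e^{C\sqrt z|\gamma|}$, after reducing $c$. \eop

Put $\eps'_a=\eps_a(2e)^{|a|}$ and
\[
\eps=\sup_\Delta\sum_a\#\{\text{slots of $a$ at }\Delta\}\,\eps'_a+\sum_{\gamma\text{ large}}\eps'_\gamma .
\]
By the counting of atoms in Section \ref{sec:model}, $\eps\le Kz^{-1/(2d)}$ when $\eta$ is small and $z$ is large. {\em This is the last condition on $\eta$, which is now fixed.}

\begin{Lemma}[sum over polymers]\label{lem:sum}
For $z$ large and every atom $a$, $\ \sum_{Y\ni a}\hat W(Y)e^{|Y|}\le\eps'_a$.
\end{Lemma}

{\bf Proof.} Root the trees at $a$, and drop the compatibility conditions between different branches. Let $y_n$ be the supremum, over slots, of the total weight of the branches of depth at most $n$ attached to that slot by one line. We show by induction that $y_n\le\frac12$, starting from $y_0=0$.

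A slot carrying $k$ unordered branches contributes at most $k!\,y_n^k/k!$, and $\sum_ky_n^k\le2$. If the slot also carries the line to the parent, it contributes at most $\sum_k(k+1)y_n^k\le4$. Hence
\[
y_{n+1}\le\sup_\Delta\sum_{\Delta'}Kj(\Delta,\Delta')\sum_{a'}\#\{\text{slots of $a'$ at }\Delta'\}\,\eps_{a'}e^{|a'|}2^{|a'|+1}\le K\eps\le\tfrac12
\]
for $z$ large. The root contributes at most $\eps_ae^{|a|}2^{|a|}=\eps'_a$. \eop

\subsection{Final bounds: the Gaussian regime}\label{sec:final2}

\begin{Proposition}[generating function]\label{prop:gen}
There are $\tau_0,K>0$, depending only on $d$, such that for $z$ large and complex $|\tau|<\tau_0$,
\[
\E\,e^{-i\tau D_R/\sqrt z}=\exp\Big(-\frac{\tau^2}2(\one_B,A\one_B)+\Upsilon(\tau)\Big).
\]
Here $\Upsilon$ is analytic, $\Upsilon(0)=0$, and $|\Upsilon|\le Kz^{-1/(2d)}R^{d-1}$.
\end{Proposition}

{\bf Proof.} For each atom $a$ we have $\sum_{a'\nsim a}\eps'_{a'}\le C\eps|a|$. By Lemma \ref{lem:sum},
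\[
\sum_{Y'\nsim Y}\hat W(Y')e^{|Y'|}\le C\eps|Y|\le|Y| .
\]
So Proposition \ref{prop:KP} applies.

Choose $\tau_0$ with $\tau_0\sup p\le\frac12$, and let $|\tau|<\tau_0$. Lemma \ref{lem:one} remains valid when one parameter $\tau_a$ moves in the disc of radius $1/(2p_a)$ around $\tau$. Cauchy's formula gives $|\partial_\tau W(Y)|\le2\hat W(Y)\sum_{a\in Y}p_a$. By Proposition \ref{prop:KP}, Lemma \ref{lem:sum} and Lemma \ref{lem:kernel}(iii),
\[
|\partial_\tau\log\cP|\le2\sum_ap_a\,\eps'_a\le2\eps\sum_\Delta p(\Delta)\le Kz^{-1/(2d)}R^{d-1}.
\]
Put $\Upsilon(\tau)=\log\cP(\tau)-\log\cP(0)$. For real $\tau$ the claimed identity follows from Lemma \ref{lem:SG} and (\ref{eq:ZP}). Both sides are analytic in the disc. \eop

{\bf Proof of Theorem \ref{th:2}.} Differentiate twice at $\tau=0$ and use Cauchy's estimate for $\Upsilon$:
\[
z^{-1}\Var(D_R)=(\one_B,A\one_B)+O(z^{-1/(2d)}R^{d-1}).
\]
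By Lemma \ref{lem:kernel}(iv), $\Var(D_R)\asymp zR^{d-1}$ for $z$ large. In the original units this is $\beta^{-1/2}R^{d-1}$.

Now fix $\beta\le\beta_0$ and write $v=\Var(D_R)$. By translation invariance $\E D_R=0$. Proposition \ref{prop:gen} then gives, for $t$ in a fixed neighbourhood of $0$,
\[
\log\E\,e^{tD_R}=\tfrac12vt^2+O(|t|^3v).
\]
Let $\sqrt v\ll|Q|\ll v$. For every real $x$,
\[
\frac v{Q^2}\log\E\exp\Big(x\,\frac{Q^2}v\,\frac{D_R}Q\Big)\longrightarrow\frac{x^2}2 .
\]
By the G\"artner--Ellis theorem \cite[Theorem 2.3.6]{DZ}, $D_R/Q$ satisfies a large deviation principle with speed $Q^2/v$ and rate $x^2/2$. Apply it to the half-line $[1,\infty)$. \eop

\subsection{Final bounds: the electrostatic regime}\label{sec:final1}

We return to the original units, and $\beta>0$ is arbitrary. Put
\[
w=|R-R'|,\qquad m=\min(w,R),\qquad \cE=\cE(R,Q).
\]
The assumptions of Theorem \ref{th:1} imply $m\to\infty$. Fix a small $\kappa>0$ and let $\ell=\kappa m$. Below, the constants $c$, $C$ and those in $O(\kappa)$ depend on $d$ only. Terms $o(\cdot)$ may depend on $\kappa$ and $\beta$. We let $\kappa\to0$ at the end.

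\medskip
{\bf Proof of Theorem \ref{th:1}.}

{\em First step (the condenser).} From the definitions,
\begin{equation}\label{eq:sizes}
|Q|\ge cR^{d-1}w,\qquad\cE\ge c\,Q^2m/R^{d-1}.
\end{equation}
For the second bound, restrict (\ref{eq:energy}) to the part of $S$ within distance $cm$ of $\partial B_R$.

We shall use two continuity properties of $\cE$.
\begin{itemize}
\item[(a)] $\cE$ is multiplied by $1+O(\kappa)$ if $R$ moves by $O(\ell)$ at fixed $R'$. Indeed, the derivative in $R$ has modulus $Q^2/(2\omega_dR^{d-1})$.
\item[(b)] $\cE$ is multiplied by $1+O(\kappa)$ if $Q$ is multiplied by $1+O(\kappa)$ at fixed $R$. Indeed, the derivative in $Q$ is the potential drop across $S$, whose modulus is at most $C\cE/|Q|$. For $w\le R$ the drop is $O(w^2)$. For $w\ge R$, both the drop and $\cE/Q$ are comparable to $Q\int_R^{R'}r^{1-d}dr$.
\end{itemize}

Let $R_1$ be a radius with $|R_1-R|\le2\ell$. Denote by $S_1,Q_1,\cE_1$ the shell, charge and energy of the pair $(R_1,R')$. Then $Q_1=(1+O(\kappa))Q$ and $\cE_1=(1+O(\kappa))\cE$. Let $\mathfrak s$ be the uniform probability measure on $\partial B_{R_1}$, and let $F$ be the compactly supported solution of
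\[
-\Delta F=|Q_1|\,\mathfrak s-\one_{S_1}.
\]
The function $F$ is radial and monotone. It equals a constant $F_0$, of the sign of $Q$, in the ball enclosed by $S_1$, and it vanishes beyond $S_1$. Integration by parts gives
\begin{equation}\label{eq:Fid}
\int|\nabla F|^2=2\cE_1=F_0|B_{R'}|-\int F .
\end{equation}

Smooth $F$ at scale $\ell$ by putting $\tilde F=\chi*\chi_{\ell-1}*F$. This is a shell function of width at most $Cw$, and $\int|\nabla\tilde F|^2\le2\cE_1$. For $0\le t\le1-\kappa$, the function $t\tilde F$ is $(\kappa,M)$-admissible with
\[
M=C|Q|/(R^{d-1}\ell).
\]
By (\ref{eq:sizes}),
\begin{equation}\label{eq:errF}
\frac{\Err(\tilde F)}{\cE}\le\frac{C|Q|(M+\log(2+w))}{\cE}\le\frac C{\ell m}+\frac{C\log(2+w)}{wm}\longrightarrow0 .
\end{equation}

{\em Second step (upper bound).} Take $R_1=R+\ell\,\mathrm{sgn}\,Q$. If $Q>0$, then $\tilde F\ge F_0\one_{B_R}$, because $\tilde F\ge0$ and $\tilde F=F_0$ on $B_R$. If $Q<0$ the same inequality holds, because $\tilde F\ge F_0$ and $\tilde F=0$ outside $B_R$. In both cases, on the event $\{D_R/Q\ge1\}$,
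\[
\int\tilde F\,(d\cN-dx)\ge F_0|B_{R'}|-\int F=2\cE_1
\]
by (\ref{eq:Fid}). Apply Markov's inequality and (\ref{eq:laplace}) with $f=0$ and $t=1-\kappa$. By (\ref{eq:errF}),
\[
\log\P(D_R/Q\ge1)\le-2\beta t\cE_1+\beta t^2\cE_1+o(\cE)=-\beta\cE\,(1+O(\kappa)+o(1)).
\]

{\em Third step (lower bound for a slightly smaller charge).} Now take $R_1=R-2\ell\,\mathrm{sgn}\,Q$ and $f=(1-\kappa)\tilde F$. By (\ref{eq:mean}), (\ref{eq:laplace}) and (\ref{eq:errF}), the relative entropy of $\P_f$ with respect to $\P$ satisfies
\begin{equation}\label{eq:ent}
H(\P_f|\P)=\frac\beta2\int|\nabla f|^2+o(\cE)\le\beta\cE\,(1+O(\kappa)+o(1)).
\end{equation}

Choose a shell function $G=\chi*G_0$ of width $\ell$, with $|\nabla G_0|\le C/\ell$ and $|\Delta G_0|\le C/\ell^2$, such that
\[
\one_{B_{R-\ell}}\le G\le\one_{B_R}\quad\text{if }Q>0,\qquad
\one_{B_R}\le G\le\one_{B_{R+\ell}}\quad\text{if }Q<0 .
\]
The smoothed surface charge of $\rho_f$ lies in $B_{R-\ell}$ if $Q>0$, and outside $B_{R+\ell}$ if $Q<0$. Also $\ell R^{d-1}\le C\kappa|Q|$. Hence
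\begin{equation}\label{eq:Grho}
\frac1Q\Big(\int G\rho_f-|B_R|\Big)\ge1-C\kappa .
\end{equation}

Let $t=c\kappa\ell^2$, with $c$ so small that $f\pm tG$ are $(\kappa/2,2M)$-admissible. Then
\[
t\int|\nabla G|^2\le Cc\,\kappa^2|Q|,\qquad
\Err(G)\le\frac{CR^{d-1}}\ell\big(M+\log(2+\ell)\big)=o(|Q|).
\]
By (\ref{eq:laplace}) and Markov's inequality, eventually
\[
\P_f\Big(\Big|\int G\,(d\cN-\rho_fdx)\Big|\ge\kappa|Q|\Big)\le2e^{-\beta t\kappa|Q|/2}\longrightarrow0 .
\]
With (\ref{eq:Grho}), the event $\Omega=\{D_R/Q\ge1-C\kappa\}$ satisfies $\P_f(\Omega)\to1$. The entropy inequality
\[
\P_f(\Omega)\log\frac1{\P(\Omega)}\le H(\P_f|\P)+\log2
\]
and (\ref{eq:ent}) give
\begin{equation}\label{eq:lower}
\log\P(\Omega)\ge-\beta\cE\,(1+O(\kappa)+o(1)).
\end{equation}
Apply this with $Q$ replaced by $Q/(1-C\kappa)$, and use (b). This proves the lower bound, unless $Q<-(1-C\kappa)|B_R|$.

{\em Fourth step (holes).} By (b), and since $\{\cN(B_R)=0\}\subset\{D_R/Q\ge1\}$ for $Q<0$, it remains to treat $Q=-|B_R|$. Then $\cE\asymp R^{d+2}$ and $M\le C/\kappa$. By Lemma \ref{lem:number}, $\P_f(\cN(B_{4R})\le R^{d+1})\to1$. So (\ref{eq:lower}) also holds for the event
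\[
\Omega'=\{\cN(B_R)\le C\kappa R^d,\ \cN(B_{4R})\le R^{d+1}\}.
\]

We now expel the remaining particles by isotropic averaging, as in \cite{Tho}. Fix the set $I$ of indices of the particles in $B_R$. Add to each $x_i$, $i\in I$, an independent uniform vector of the annulus $\{2R<|y|<3R\}$. The new points lie in $B_{4R}\setminus B_R$.

The energy $\sum_{i<j}g(x_i-x_j)$ has Laplacian at most $1$ in each variable. So its mean increases by at most $CR^2|I|$. The annulus has a larger volume than $B_R$, so the move does not increase Lebesgue density. By Jensen's inequality, the part of $\P(\Omega')$ corresponding to $I$ is at most
\[
e^{C\beta R^2|I|}\;\P\big(\cN(B_R)=0,\ \cN(B_{4R})\le R^{d+1},\ x_i\in B_{4R}\text{ for all }i\in I\big).
\]
Sum over the sets $I$ with $|I|\le C\kappa R^d$. Each configuration is counted at most $2^{R^{d+1}}$ times. Therefore
\[
\log\P(\cN(B_R)=0)\ge\log\P(\Omega')-C\beta\kappa R^{d+2}-R^{d+1}\ge-\beta\cE\,(1+O(\kappa)+o(1)).
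\]
Letting $\kappa\to0$ completes the proof. \eop

\section{List of notations}

\begin{enumerate}
\item (the plasma) $\cN$ is the counting measure and $D_R$ the charge of $B_R$. For a prescribed charge $Q$, $R'$ is the second radius of the shell $S$, and $\cE$ is the energy (\ref{eq:energy}).
\item (tilts, Section 2) $\P_f$ is the tilted law, $\rho_f$ its background and $V$ the potential. A star denotes convolution with $\chi$. The bounds on the background are $\kappa$ and $M$.
\item (fields, Section 4) $z$ is the density in Debye units and $\eta$ the smoothing scale. The intermediate field is $\sigma$, and $\cB$ is its mass. The field $\xi$ has the screened covariance $\Gamma$. A shift $u$ costs the energy $\frac12(u,Au)$ and leaves the residual field $\sT u$.
\item (expansion, Sections 5 and 6) $\Delta$ is a cube, $X$ a block, $\gamma$ a contour, $a$ an atom, $o$ a slot and $Y$ a polymer. The weight $p$ is concentrated near $\partial B_R$.
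\end{enumerate}

\end{document}
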